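\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumitem,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\eps}{\epsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{A flower theorem for parabolic germs with an attracting direction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We classify the orbits in a full neighborhood of the fixed point for every germ of $(\C^2,0)$ tangent to the identity whose quadratic part lies in an explicit open set. This set is dense among quadratic parts with an attracting direction, and the higher order terms are arbitrary. An orbit which stays near the origin enters a parabolic domain, lands on a parabolic curve, or lands on one of a family of holomorphic disks, which we code by a countable Markov shift. In particular, the parabolic basins make up the whole interior of the stable set. We also determine when Camacho's theorem extends to such a germ: it is topologically conjugate to the time-one map of its quadratic part if and only if every non-attracting characteristic direction is tangent to a smooth invariant analytic curve.
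\end{abstract}

\section{Introduction}

A holomorphic germ $f$ of $(\C^2,0)$ is \emph{tangent to the identity} if
\[
f(z)=z+P(z)+O(|z|^3),
\]
with $P$ homogeneous of degree two. Its \emph{stable set} $K_r$ is the set of points whose forward orbit stays in the open ball $B_r$. In one variable, the Leau--Fatou flower theorem describes the stable set, and Camacho \cite{Cam} and Shcherbakov \cite{Shc} showed that the germ is topologically conjugate to the time-one map of its leading term. Describing the dynamics in a full neighborhood of the origin in several variables is a central open problem of the subject \cite{AT,Ab}. We solve it here for an open set of germs.

A line $L$ through the origin is \emph{characteristic} if $P(L)\subset L$. A generic $P$ has exactly three such lines and vanishes identically on none of them, which we assume throughout. Choose linear coordinates with $L=\{y=0\}$ and $P(1,0)=(1,0)$, and write
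\[
P(1,u)=(p(u),q(u)),\qquad Q(u)=q(u)-up(u).
\]
The numbers $\lambda=-Q'(0)$ and $\beta=1/\lambda$ depend only on $L$, and the three values of $\beta$ sum to $1$. We call $L$ \emph{attracting} if $\Re\beta<0$ and a \emph{saddle} if $\Re\beta>0$. By work of \'Ecalle and Hakim \cite{Ec,Hak,AR}, an open set of orbits converges to $0$ tangentially to each attracting line, and each saddle line carries a holomorphic disk of such orbits, its \emph{attracting parabolic curve}.

We say $P$ is \emph{admissible} if at least one line is attracting and
\[
\Re\beta\notin\{0,\tfrac12,\tfrac14,\tfrac16,\dots\}
\]
for all three lines. This is an open and dense condition among quadratic parts with an attracting line. For example, $P=(x^2,y^2)$ is admissible, with $\beta=1,1,-1$.

\paragraph{The stable set.}

A \emph{connection} is a real trajectory of $\dot z=P(z)$ with maximal interval $(0,1)$, which arrives from infinity along a saddle line and leaves along a saddle line. In \S\ref{sec:flow}, we show that an admissible $P$ has finitely many connections. They are the edges of a directed graph whose vertices are the saddle lines.

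The higher order terms of $f$ enter through two integers $m(L,\pm)\geq0$ for each saddle line, defined in \S\ref{sec:curves}. They record the exponential order of the splitting between the parabolic curves of $f$ and $f^{-1}$. We say $L$ has $m(L,+)+m(L,-)$ \emph{gates}. It has none exactly when it is tangent to a smooth invariant analytic curve.

An \emph{itinerary} is a sequence $\omega=(g_i,e_i,n_i)_{i\in\Z}$, where $(e_i)$ is a path in the graph, $g_i$ is a gate of the line between $e_{i-1}$ and $e_i$, and $n_i\geq N$ is an integer. Here $N$ is a large constant depending on $f$. Roughly, an orbit \emph{follows} $\omega$ if it shadows a rescaled copy of $e_i$ for $n_i$ iterations between the gates $g_i$ and $g_{i+1}$ (see Definition~\ref{def:follow}).

\begin{thm}\label{T:flower}
Let $f$ be a germ with admissible quadratic part.
\begin{enumerate}
\item Each itinerary $\omega$ is followed by exactly one two-sided orbit. The points whose forward orbit follows $\omega$ for $i\geq0$ form an embedded holomorphic disk $D_\omega$. These orbits stay in a ball of radius $O(1/\log\inf n_i)$, and a forward orbit determines the tail of its itinerary.
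\item For small $r$, the orbit of each nonzero point of $K_r$ does exactly one of the following:
\begin{enumerate}[label=(\alph*)]
\item it converges to $0$ tangentially to an attracting line;
\item it lands on the attracting parabolic curve of a saddle line;
\item it lands on a disk $D_\omega$.
\end{enumerate}
\item For small $r$, the interior of $K_r$ is its set of points of type (a).
\end{enumerate}
\end{thm}

\begin{cor}\label{C:periodic}
Every periodic orbit in a small punctured ball is a saddle and follows a periodic itinerary, and every periodic itinerary is followed by a periodic orbit. The orbits converging to $0$ with no tangent direction are exactly those of type (c) with $n_i\to\infty$.
\end{cor}

For an open dense set of higher order terms, every saddle line has gates (Proposition~\ref{P:generic}), and then all three types occur.

\paragraph{Topological conjugacy.}

Abate and Tovena \cite{AT} state the conjecture that a generic germ is topologically conjugate to the time-one map of a homogeneous vector field. In \S\ref{sec:conjugacy}, we find exactly when the natural candidate is a model for $f$.

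\begin{thm}\label{T:camacho}
A germ $f$ with admissible quadratic part $P$ is locally topologically conjugate to the time-one map of $P$ if and only if every saddle line is tangent to a smooth $f$-invariant analytic curve.
\end{thm}

The condition always holds for the polynomial map $z+P(z)$. By Proposition~\ref{P:generic}, it fails for generic higher order terms.

Our results do not cover germs of higher order, or the remaining open set of quadratic parts, where all three lines are saddles. For real $\beta$, the flow of such a $P$ is the geodesic flow on the double of an arbitrary Euclidean triangle, and the finiteness on which we rely is lost.

\paragraph{Relation to earlier work.}

Most general results construct stable manifolds without accounting for all nearby orbits; see the surveys \cite{Ab,LH}. L\'opez-Hernanz, Raissy, Rib\'on and Sanz-S\'anchez \cite{LRRS} account for all orbits asymptotic to a formal invariant curve. Flower theorems in a full neighborhood were proved by L\'opez-Hernanz and Rosas \cite{LR} and Morvan \cite{Mor} for classes of germs with non-isolated fixed points. Open sets of orbits converging with no tangent direction exist for other germs; see Boc Thaler \cite{BT}.

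The closest work is that of Abate and Tovena \cite{AT}. They identified the trajectories of a homogeneous vector field with geodesics of a meromorphic connection, and so described the dynamics of a large class of homogeneous time-one maps. We use their identification. To our knowledge, no such description was known for an open set of germs with an isolated fixed point.

Our polygonal models are simple cases of the decompositions of Buff, Ch\'eritat and Tahar \cite{BCT}. The splitting of parabolic curves goes back to \'Ecalle \cite{Ec}, and was analyzed for the H\'enon map by Gelfreich and Sauzin \cite{GS}. We code orbits by boundary value problems as in Shilnikov \cite{Shi}, and we build the conjugacy by Moser's path method, solving the linearized equation as in Robbin \cite{Rob}.

\section{The homogeneous flow}\label{sec:flow}

In this section, we determine the real trajectories of an admissible $P$ by building its affine surface from Euclidean pieces. We write $C$ for constants which may change from line to line.

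\paragraph{The affine structure.}

With $u=y/x$, the flow is $\dot x=x^2p(u)$, $\dot u=xQ(u)$, so
\[
\ddot u=\frac{p+Q'}{Q}\,\dot u^2 .
\]
The primitives $\zeta$ of $\exp\bigl(-\int(p+Q')/Q\bigr)\,du$ are therefore affine functions of time. They are the charts of a complex affine structure on $\mathbb P^1$ minus three points, whose nonconstant geodesics correspond to the trajectories off the characteristic lines. Near a line, $d\zeta$ is a unit times $u^{\beta-1}du$, so the line is a cone point of order $\beta-1$.

Affine structures with cone points are the same as connections with regular singularities on the cotangent bundle. On a closed surface of genus $g$ the orders sum to $2g-2$, and two structures with the same cone points and orders differ by a holomorphic one-form \cite[\S2]{ABW}. Thus the three values of $\beta$ sum to $1$, and they determine our affine sphere.

\paragraph{Saddle charts.}

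At a saddle line, we may change the coordinate $u$ so that $\zeta=u^\beta$. Put $w=\zeta/\dot\zeta=-(1+O(u))/x$. The functions $w$ and $u$ are homogeneous of degrees $-1$ and $0$, and the flow is
\[
\dot w=1,\qquad \dot u=\lambda u/w.
\]
After scaling $u$, these coordinates are defined near the cone $\{|u|\leq1\}$, which we call the \emph{chart} of the line. We take these cones thin enough to be disjoint from each other and from the other lines. For $c\neq0$, let $\gamma_c^\pm$ be the maximal trajectory given by
\[
(w,u)=(t,\;c(\pm t)^\lambda)\qquad\text{for small }\pm t>0.
\]
These correspond to the geodesics leaving and entering the cone point, in the direction $\Im(\beta\log c)$ modulo the total angle $2\pi\Re\beta$. We have $\gamma_c^-(t)=-\gamma_c^+(-t)$ and $\gamma^\pm_{c\mu^\lambda}(t)=\mu\gamma^\pm_c(\mu t)$ for $\mu>0$. Differentiating in $\mu$ gives
\begin{equation}\label{eq:variation}
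\lambda c\,\partial_c\gamma_c^\pm(t)=\gamma_c^\pm(t)+tP(\gamma_c^\pm(t)).
\end{equation}
A connection $e$ determines nonzero numbers $a_e,b_e$ by $e(t)=\gamma^+_{a_e}(t)=\gamma^-_{b_e}(t-1)$.

\paragraph{Traps.}

At an attracting line, we use $w=-1/x$ and $u=y/x$.

\begin{lem}\label{L:trap}
Let $0<\delta_0\ll\theta_0\ll1$. An orbit of $f$ starting near $0$ in the cone $\{|u|<\delta_0,\ |\arg w|<\theta_0\}$ stays in this cone. Along it, $|w|$ grows by at least $1/2$ at each step, $u\to0$, and the derivatives of the iterates are uniformly bounded in the norm $|dw/w|+|du|$.
\end{lem}

\begin{proof}
The map is $w_1=w+p(u)+O(w^{-1})$, $u_1=u-Q(u)/w+O(w^{-2})$, and $\Re\lambda<0$. For some $\nu>0$, this gives $|u_1|\leq(1-\nu/|w|)|u|+C/|w|^2$, and the claims about the orbit follow. Differentiating, we get for large $|w|$
\begin{align*}
|dw_1/w_1|&\leq(1-1/(4|w|))\,|dw/w|+C|du|/|w|,\\
|du_1|&\leq(1-\nu/|w|)\,|du|+C\delta_0|dw/w|/|w|.
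\end{align*}
Hence $|dw/w|+(C/\nu)|du|$ does not increase if $\delta_0$ is small.
\end{proof}

Let $\cT$ be the union of these cones over the attracting lines. The cone $-\cT$ plays the same role for $f^{-1}$. For a saddle line and a sign $\eps$, put $\kappa_\eps=\exp(-\eps\pi i\lambda)$.

\begin{prop}\label{P:flow}
Let $P$ be admissible.
\begin{enumerate}
\item Every trajectory off the characteristic lines either enters $\cT$ or is a time translate of some $\gamma_c^-$.
\item There are finitely many connections, and at least one starts at each saddle line.
\item If $\gamma_c^-$ is a rescaled connection, then $\gamma^+_{\kappa_\eps c}$ is not, for either sign $\eps$.
\end{enumerate}
\end{prop}

\begin{proof}
We construct an affine sphere with the given values of $\beta$ from a compact \emph{core} and one or two \emph{ends}. To attach an end to a polygonal boundary component, erect a perpendicular half-strip on each side, and insert an infinite sector of positive angle at each corner. One ray of each sector is glued by a real dilation, whose ratio we may choose.

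A vertex is a cone point with $2\pi\Re\beta$ equal to its total angle. An end whose sector angles sum to $\theta$ is a punctured neighborhood of a cone point with $2\pi\Re\beta=-\theta$. Indeed, if its holonomy has a fixed point $\zeta_0$, then $(\zeta-\zeta_0)^{1/\beta}$ is a coordinate vanishing at infinity. Otherwise, the end is the usual model for a pole of a meromorphic one-form. In all cases, the dilations control $\Im\beta$. It suffices to prescribe two values of $\beta$, as the sum determines the third.
\begin{enumerate}[label=(\Roman*)]
\item If two lines are attracting, the core is a segment with its endpoints identified. Attach an end on each side, with the two attracting values of $\beta$.
\item If there are two saddles, both with $\Re\beta_j>1/2$, the core is a segment. Attach one end along its two sides, with sector angles $2\pi\Re\beta_j-\pi$ and dilations giving $\Im\beta_j$ at the endpoints.
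\item If there are two saddles and $\Re\beta_1<1/2$, the core is the triangle with vertices $0,1,\exp(2\pi i\beta_1)$, with the two sides at $0$ glued by a linear map. Attach an end along the third side, with the attracting value of $\beta$.
\end{enumerate}

An end has an outward direction field, perpendicular to the core in the half-strips and radial in the sectors. The angle it makes with a geodesic is constant in a half-strip, and in a sector it decreases by the polar angle swept out. So a geodesic in an end crosses finitely many sectors. A geodesic leaving the core has angle less than $\pi/2$, so it never returns. In the core of (III), a geodesic sweeps out an angle less than $\pi$ around $0$, so it crosses the glued side finitely often. Hence every geodesic either hits a vertex, or is eventually a Euclidean ray tending to an attracting cone point. In the second case, $t\to\infty$, $u\to0$ and $\dot w\to1$, so the trajectory enters $\cT$. This proves (1).

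Geodesics joining vertices lie in the core. In (I) and (II), there is only the segment. In (III), there are the glued side and chords from $1$ to $\exp(2\pi ik\beta_1)$ with $2|k|\Re\beta_1<1$. This proves (2).

Statement (3) says that no two of these geodesics, equal or not, leave a vertex in directions differing by $\pi$ modulo the total angle. In (I) and (II), the angles between successive directions exceed $\pi$. At the vertex $0$ of (III) there is one direction, and $\pi$ is not a multiple of $2\pi\Re\beta_1$ by admissibility. At the other vertex, the directions lie in a sector of angle less than $\pi$, whose complement has angle greater than $\pi$.
\end{proof}

\section{Parabolic curves}\label{sec:curves}

In this section, we study $f$ in a saddle chart, where it has the form
\begin{equation}\label{eq:chart}
w_1=w+1+O(w^{-1}),\qquad u_1=u+\lambda u/w+O(w^{-2}),
\end{equation}
with errors holomorphic in $(1/w,u)$. Since $\Re w$ grows by at least $1/2$ at each step, an orbit segment in the chart satisfies $\sum|w_k|^{-2}=O(1/\min|w_k|)$.

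Fix $\eta\in(0,1)$ with $4\eta|\Im\lambda|<\Re\lambda$ for each saddle line. For large $R$, put
\[
\Sigma^+=\{|\Im w|>\eta(R-\Re w)\},\qquad \Sigma^-=-\Sigma^+.
\]
Their intersection has two convex components $\Omega^\eps=\{\eps\Im w>\eta(R+|\Re w|)\}$. The constructions below are first made with a smaller $\eta$, so that Cauchy estimates apply on these sectors, and $R$ is increased when needed.

\paragraph{Almost invariant coordinates.}

The first part of the next lemma is due to \'Ecalle and Hakim. We include a proof because we need wide sectors.

\begin{lem}\label{L:curves}
There are holomorphic functions $\varphi^\pm=O(1/w)$ on $\Sigma^\pm$ whose graphs $u=\varphi^\pm(w)$ are invariant under $f^{\pm1}$. For $w\in\Sigma^\pm$, the functions
\[
c^\pm=(u-\varphi^\pm(w))(\pm w)^{-\lambda}
\]
satisfy $c^\pm\circ f^{\pm1}=c^\pm\cdot(1+O(w^{-2}))$.
\end{lem}

\begin{proof}
We treat the plus sign. By \eqref{eq:chart}, $w_1=w+1+E_1$ and $u_1w_1^{-\lambda}=uw^{-\lambda}+E_2$, with $E_1=O(w^{-1})$ and $E_2=O(w^{-2-\lambda})$. Given $w_0\in\Sigma^+$, consider the equations
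\[
w_n=w_0+n+\sum_{k<n}E_1(w_k,u_k),\qquad u_n=-w_n^\lambda\sum_{k\geq n}E_2(w_k,u_k)
\]
in the unknown sequence $\bigl(w_n/(w_0+n)-1,\,u_n\bigr)\in\ell^\infty$. Since $|w_0+n|\asymp|w_0|+n$, the right sides map a fixed small ball holomorphically into a ball of radius $O(1/|w_0|)$. For large $R$, there is a unique fixed point, holomorphic in $w_0$. It is an orbit, and we set $\varphi^+(w_0)=u_0$. Uniqueness gives invariance.

The function $u_1-\varphi^+(w_1)$ vanishes on the graph, and its derivative in $u$ is $1+\lambda/w+O(w^{-2})$. This gives the estimate for $c^+$.
\end{proof}

The graph of $\varphi^+$ is the attracting parabolic curve. An orbit near $0$ which stays in the chart forever lands on it. Indeed, $w$ enters $\Sigma^+$, and then $c^+$ tends to $0$ while changing only by a factor close to $1$.

\begin{lem}\label{L:limit}
Let $z_\nu\to0$ and $T_\nu\to\infty$.
\begin{enumerate}
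\item If $T_\nu z_\nu\to z\neq0$, then $T_\nu f^{\lfloor T_\nu t\rfloor}(z_\nu)$ converges to the trajectory through $z$, locally uniformly on its maximal interval.
\item If $z_\nu$ lies in a saddle chart with $w\in\Sigma^+$, $w=o(T_\nu)$ and $T_\nu^\lambda c^+\to c\neq0$, then the same holds for $t>0$ with limit $\gamma_c^+$. The symmetric statement holds for $c^-$ and $t<0$.
\item Suppose the forward limit in (1) or (2) is $\gamma^-_b(t-t_0)$, and the forward orbits of the $z_\nu$ lie in balls shrinking to $0$. Then at some time $(t_0+o(1))T_\nu$, the orbit is in the chart of the terminal line, with $|\Re w|\leq1$, $u\to0$ and $T_\nu^\lambda c^-\to b$.
\end{enumerate}
\end{lem}

\begin{proof}
Since $Tf(z/T)=z+P(z)/T+O(T^{-2})$, part (1) is the convergence of Euler's method.

For (2), while the orbit is in the chart and $k=O(T_\nu)$, we have $w_k=k+o(T_\nu)$, and $c^+$ changes by a factor $1+o(1)$. For small $t$, the orbit therefore stays in the chart until time $T_\nu t$, when $u=\varphi^++c^+w^\lambda\to ct^\lambda$. Now apply (1).

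For (3), start at time $T_\nu(t_0-t)$ with $t$ small, where $w/T_\nu\to-t$ and $T_\nu^\lambda c^-\to b$. As $|w|$ is large along the whole orbit, $w\in\Sigma^-$ while $\Re w\leq1$. So $c^-$ changes by a factor $1+o(1)$, and the orbit stays in the chart until it reaches $|\Re w|\leq1$. This takes $(t+o(1))T_\nu$ steps. At that time $w=o(T_\nu)$, so $u\to0$.
\end{proof}

\paragraph{Splitting.}

Over $\Omega^\eps$, the two coordinates are related by
\begin{equation}\label{eq:jump}
c^+-\kappa_\eps c^-=S(w),\qquad S=(\varphi^--\varphi^+)\,w^{-\lambda}.
\end{equation}

\begin{lem}\label{L:splitting}
Either $S\equiv0$ on $\Omega^\eps$, or there is an integer $m\geq1$ such that $S=\exp\ell$ there, with $\ell'(w)\to2\pi i\eps m$ as $w\to\infty$.
\end{lem}

\begin{proof}
Take $\eps=+$. On the graph of $\varphi^-$, the map $f^{-1}$ is $h(w)=w-1+O(w^{-1})$, with $h'=1+O(w^{-2})$. The derivatives of the iterates of $h$ converge on $\Sigma^-$ to a function $1+O(1/w)$, whose primitive $v$ satisfies $v\circ h=v-1$. Since $S$ is the restriction of $c^+$ to this graph, in the coordinate $v$ we have $S(v+1)=S(v)\exp\mu(v)$, with $\mu=O(v^{-2})$ holomorphic. Define
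\[
M(v)=\int\frac{\mu(s)\,ds}{1-\exp(2\pi i(v-s))},
\]
along a path from a fixed base point to $i\infty$ which passes between $v-1$ and $v$. The residue theorem gives $M(v+1)-M(v)=\mu(v)$. As $\mu$ is integrable, $M$ is bounded in a vertical half-strip of width one, and so by this relation in the whole sector.

The function $S\exp(-M)$ is periodic and tends to $0$ at $i\infty$. So it is either zero, or $\exp(2\pi imv)$ times a function with a nonzero limit, for some $m\geq1$. In the second case $\ell=2\pi imv+O(1)$, and the Cauchy estimate gives the claim.
\end{proof}

We let $m(L,\eps)$ be this integer, or $0$ if $S\equiv0$. A \emph{gate} is a triple $(L,\eps,j)$ with $0\leq j<m(L,\eps)$. We take $R$ so large that $|\ell'/(2\pi i\eps m)-1|<1/2$, so that $\ell$ is injective.

If $L$ has no gates, then $\varphi^\pm$ glue to a function holomorphic at $w=\infty$, whose graph is a smooth invariant curve tangent to $L$. Conversely, such a curve must contain both graphs, by the observation after Lemma~\ref{L:curves}. The following Melnikov argument shows that this is rare.

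\begin{prop}\label{P:generic}
Among the bounded holomorphic maps on a fixed ball with $2$-jet $z+P(z)$, those with all $m(L,\eps)\geq1$ are open and dense in the supremum norm.
\end{prop}

\begin{proof}
The fixed point in Lemma~\ref{L:curves} depends holomorphically on $f$, which gives openness. Suppose $S\equiv0$ on $\Omega^\eps$, and let $z_k=(x_k,y_k)$, $k\in\Z$, be the orbit of a point on the common graph. For $d\geq3$, put $f_t=(\mathrm{id}+t(0,x^d))\circ f$. If $S\equiv0$ for all small $t$, this orbit persists, and its derivative in $t$ is a solution of $X_k=Df\,X_{k-1}+x_k^d\partial_y$ which is bounded in the norm $|dw/w|+|du|$.

Let $\alpha_k$ be the covector $dc^+$ at $z_0$, transported along the orbit. By Lemma~\ref{L:curves}, it is a bounded multiple of $dc^\pm$ for $\pm k\geq0$, so $\alpha_k(X_k)\to0$ at both ends. Summing gives $\sum_k\alpha_k(\partial_y)x_k^d=0$. The $x_k$ are distinct and comparable to $1/|k|$, and $0\neq\alpha_k(\partial_y)=O(|k|)$. So the meromorphic function $\sum_k\alpha_k(\partial_y)x_k^3/(1-sx_k)$ of $s$ has poles, and the sum cannot vanish for all $d$. This gives density for each pair $(L,\eps)$.
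\end{proof}

\section{Itineraries}\label{sec:itineraries}

In this section, we prove the first part of Theorem~\ref{T:flower}. We parametrize the orbit segments near a connection by the $w$-coordinates of their endpoints, and then join the segments using \eqref{eq:jump}.

\paragraph{Transits.}

Let $e$ be a connection whose initial and terminal lines have exponents $\lambda$ and $\lambda'$.

\begin{lem}\label{L:transit}
For every small $\rho>0$ there is $R_1$ with the following property. Let $w\in\Sigma^+$, $w'\in\Sigma^-$ and $R_1<|w|,|w'|<n/R_1$. There is a unique orbit segment $z_0,\dots,z_n$ with
\[
w(z_0)=w,\quad c^+(z_0)=an^{-\lambda},\qquad w(z_n)=w',\quad c^-(z_n)=bn^{-\lambda'},
\]
where $|a/a_e-1|<\rho$ and $|b/b_e-1|<\rho$. It is holomorphic in $(w,w')$ and lies in the ball of radius $C/\min(|w|,|w'|)$. As $R_1\to\infty$, $nz_{\lfloor nt\rfloor}\to e(t)$ locally uniformly on $(0,1)$.
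\end{lem}

We call this segment the \emph{transit} along $e$ from $w$ to $w'$.

\begin{proof}
Define $z_0$ and $z_n$ from $(a,b)$ by these formulas, and put $k=\lfloor n/2\rfloor$. By Lemma~\ref{L:limit}, as $R_1\to\infty$,
\[
n\bigl(f^k(z_0)-f^{k-n}(z_n)\bigr)\longrightarrow\gamma_a^+(1/2)-\gamma_b^-(-1/2)
\]
uniformly near $(a_e,b_e)$. The limit vanishes at $(a_e,b_e)$. By \eqref{eq:variation}, its partial derivatives there are nonzero multiples of $z\pm P(z)/2$, where $z=e(1/2)$. These are independent because $z$ is not on a characteristic line. By Rouch\'e's theorem, the left side has a unique zero in the bidisk, which is simple and tends to $(a_e,b_e)$. The middle of the segment has size $O(1/n)$, and near its ends the size is controlled by \eqref{eq:chart}.
\end{proof}

\paragraph{Matching at a gate.}

Suppose $e'$ ends and $e$ starts at $L$. By Proposition~\ref{P:flow}(3), the function
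\[
\sigma(s,t)=a_et^{-\lambda}-\kappa_\eps b_{e'}s^{-\lambda}
\]
has no zeros for $s,t>0$. Fix a continuous logarithm of it for each $(e',e,\eps)$. By homogeneity, and since one term dominates as $s/t\to0$ or $\infty$,
\begin{equation}\label{eq:sigma}
\log\sigma(s,t)=-\lambda\log\min(s,t)+O(1).
\end{equation}
In particular, changing either term by a factor $1+O(\rho)$ changes $\sigma$ by such a factor.

Given an itinerary with $g_i=(L,\eps,j)$, put $\sigma_i=\sigma(n_{i-1},n_i)$, and define $\hat w_i\in\Omega^\eps$ by
\begin{equation}\label{eq:center}
\ell(\hat w_i)=\log\sigma_i+2\pi ij.
\end{equation}
For large $N$, Lemma~\ref{L:splitting} gives a unique solution, and
\begin{equation}\label{eq:height}
\hat w_i=(1+o(1))\,\frac{i\eps\lambda}{2\pi m}\log\min(n_{i-1},n_i).
\end{equation}
By our choice of $\eta$, the ray through $i\eps\lambda$ points into the interior of $\Omega^\eps$. Let $\Delta_i$ be the open disk about $\hat w_i$ of radius $\tau=1/(4\max m)$.

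\begin{definition}\label{def:follow}
An orbit $(z_k)$ \emph{follows} the itinerary if, for the times $k_0=0$ and $k_{i+1}=k_i+n_i$, we have $w_i:=w(z_{k_i})\in\Delta_i$, and the segment from $k_i$ to $k_{i+1}$ is the transit along $e_i$ from $w_i$ to $w_{i+1}$. For a forward orbit, we require this for $i\geq0$.
\end{definition}

We choose the constants in the order $\rho$, $R_1$, $N$. By \eqref{eq:height}, Lemma~\ref{L:transit} applies to all of these transits.

\begin{prop}\label{P:realize}
Each itinerary is followed by a unique two-sided orbit. For each $w_0\in\Delta_0$, it is followed by a unique forward orbit starting with that value of $w$, and this orbit is holomorphic in $w_0$.
\end{prop}

\begin{proof}
Let $(a_i,b_i)$ be the parameters of the transit from $w_i$ to $w_{i+1}$. By \eqref{eq:jump}, two consecutive transits fit together if and only if
\[
S(w_i)=a_in_i^{-\lambda}-\kappa_\eps b_{i-1}n_{i-1}^{-\lambda}.
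\]
The right side is $\sigma_i\exp H_i$, where $H_i=O(\rho)$ is holomorphic in $w_{i-1},w_i,w_{i+1}$ on the disks of radius $2\tau$. Since $|\ell-\ell(\hat w_i)|<\pi$ on $\Delta_i$, the equation is equivalent to
\begin{equation}\label{eq:fixed}
w_i=\ell^{-1}\bigl(\ell(\hat w_i)+H_i(w_{i-1},w_i,w_{i+1})\bigr).
\end{equation}
The right side of \eqref{eq:fixed} is within $O(\rho)$ of $\hat w_i$. For small $\rho$, it is within $\tau/2$, and its three partial derivatives are at most $1/6$ by the Cauchy estimate. So \eqref{eq:fixed} is a contraction in the supremum norm, both for $i\in\Z$ and for $i\geq1$ with $w_0$ given.
\end{proof}

The initial points of these forward orbits form a graph $D_\omega$ over $\Delta_0$. We note for later use that two solutions of \eqref{eq:fixed} at the index $i$ satisfy
\begin{equation}\label{eq:decay}
|w_i-w_i'|\leq\tfrac12\max\bigl(|w_{i-1}-w_{i-1}'|,\,|w_{i+1}-w_{i+1}'|\bigr).
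\end{equation}

\paragraph{Recovering the itinerary.}

A \emph{$\delta$-passage} is a time at which an orbit lies in a saddle chart with $|u|<\delta$ and $|\Re w|\leq1$.

\begin{lem}\label{L:phase}
Consider an orbit segment in a chart with $w\in\Omega^\eps$, where $m\geq1$. Suppose $|c^+|+|c^-|\leq C|S|$ at one of its points. As $\min|w|\to\infty$, the functions $c^\pm$ vary along the segment by factors $1+o(1)$, and $\ell(w(z_k))-2\pi i\eps mk$ varies by $o(1)$.
\end{lem}

\begin{proof}
The claim for $c^\pm$ follows from Lemma~\ref{L:curves}, and then it holds for $S$ by \eqref{eq:jump}. So the last quantity is constant modulo $2\pi i\Z$, up to $o(1)$. It changes by $o(1)$ at each step by Lemma~\ref{L:splitting}, so it cannot jump.
\end{proof}

\begin{prop}\label{P:unique}
If two iterates of a point follow itineraries, then the times and symbols of these itineraries eventually agree.
\end{prop}

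\begin{proof}
Near the ends of a connection, $w$ is real. So there is $\delta_*>0$ with $|u|>2\delta_*$ at all points of connections which lie in a chart with $\Re w=0$. By Lemma~\ref{L:transit}, for large $N$ no $\delta_*$-passage occurs in the middle of a transit. During the remaining interval around $k_i$, the orbit is in a chart and $\Re w$ increases. It crosses the strip $|\Re w|\leq1$ once, within $O(|w_i|)$ steps of $k_i$ and with $u=O(1/w_i)$.

The orbit therefore determines these crossings, with their lines and signs. By \eqref{eq:height}, it determines $n_i$ up to $O(\log n_i)$. It then determines $e_i$, since $n_i^\lambda c^+$ is close to $a_{e_i}$ and $\rho$ is small. It also determines $\log\sigma_i$ up to $o(1)$.

Finally, let $(k,j)$ and $(k',j')$ be two candidates for $k_i$ and the index of the gate. By \eqref{eq:fixed}, the values of $\ell$ at these times are within $O(\rho)+o(1)$ of $\log\sigma_i+2\pi ij$ and $\log\sigma_i+2\pi ij'$. Lemma~\ref{L:phase} gives $\eps m(k-k')=j-j'$, so $(k,j)=(k',j')$.
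\end{proof}

\section{The stable set}\label{sec:stable}

In this section, we complete the proof of Theorem~\ref{T:flower}. The main step is to show that there are no orbits other than those already found.

\begin{prop}\label{P:exhaust}
For small $r$, a forward orbit in $B_r\setminus\{0\}$ which meets neither $\cT$ nor an attracting parabolic curve lands on some $D_\omega$.
\end{prop}

\begin{proof}
All orbits in this proof are of this kind.

\emph{Step 1. Given $\delta>0$, the orbit has a $\delta$-passage if $r$ is small.} It cannot stay forever in a saddle chart. Nor can it stay in the cone $|u|<\delta_0$ about an attracting line, since there $w$ increases by $1+O(\delta_0)$ at each step and the orbit would enter $\cT$. So it has a point $z$ outside all of these cones. Along any sequence of such orbits with $r\to0$, a subsequence of the $z/|z|$ converges to a point off the lines. Its trajectory cannot enter the open cone $\cT$, by Lemma~\ref{L:limit}(1). Proposition~\ref{P:flow}(1) and Lemma~\ref{L:limit}(3) now give passages with $u\to0$.

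\emph{Step 2. Given $\delta'>0$, the following holds if $\delta$ and $r$ are small. Each $\delta$-passage $k$ is followed by a $\delta'$-passage $k+n$ such that, for some connection $e$ joining their lines,}
\begin{equation}\label{eq:accuracy}
|n^\lambda c^+(z_k)/a_e-1|<\rho/2,\qquad |n^{\lambda'}c^-(z_{k+n})/b_e-1|<\rho/2.
\end{equation}
Consider a sequence of passages with $\delta,r\to0$. We have $c^+\neq0$, so we may put $T=|c^+|^{-1/\Re\lambda}$. Since $c^+w^\lambda=u-\varphi^+\to0$, we have $w=o(T)$. Along a subsequence, $T^\lambda c^+\to c$ with $|c|=1$. As in Step 1, $\gamma_c^+$ does not enter $\cT$, so it is a rescaled connection $e(t/t_0)/t_0$. Lemma~\ref{L:limit}(3) gives the next passage, with $n/T\to t_0$. Both quantities in \eqref{eq:accuracy} then tend to $0$.

\emph{Step 3. Iteration.} Choose $\delta'$ so that Step 2 gives \eqref{eq:accuracy} after every $\delta'$-passage. Then choose $\delta<\delta'$ so that the passage following a $\delta$-passage is a $\delta'$-passage. Starting from a $\delta$-passage $k_0$, we obtain passages $k_1=k_0+n_0$ and $k_2=k_1+n_1$. At time $k_1$, equations \eqref{eq:jump}, \eqref{eq:sigma} and \eqref{eq:accuracy} give
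\begin{equation}\label{eq:balance}
S(w)=\sigma(n_0,n_1)(1+O(\rho)),\qquad |c^+|+|c^-|\leq C|S(w)|.
\end{equation}
Hence $|u-\varphi^+|\leq C|\varphi^--\varphi^+|$, and so $u=O(r)$. For small $r$, the time $k_1$ is again a $\delta$-passage. By induction, we obtain passages $k_i$ with \eqref{eq:accuracy} and \eqref{eq:balance} for all $i\geq1$. In particular, $m\geq1$ at each of them, and $|w_i|\asymp\log\min(n_{i-1},n_i)$ by Lemma~\ref{L:splitting}. So the $n_i$ tend to infinity uniformly as $r\to0$.

\emph{Step 4. Adjusting the times.} By \eqref{eq:balance}, $\ell(w_i)=\log\sigma_i+2\pi iq_i+O(\rho)$ for an integer $q_i$. Choose $d_i\in\Z$ so that $j_i=q_i+\eps md_i$ lies in $[0,m)$. This defines a gate. By \eqref{eq:center} and Lemma~\ref{L:splitting}, $w_i+d_i=(1+o(1))\hat w_i$. So $d_i=O(|w_i|)$, and between the times $k_i$ and $k_i+d_i$ the orbit stays in the chart, over $\Omega^\eps$.

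Replace each $k_i$ by $k_i+d_i$. This changes $n_i$ by $O(\log n_i)$, and so changes $\log\sigma_i$ by $o(1)$. By Lemma~\ref{L:phase}, the inequalities \eqref{eq:accuracy} persist with $\rho$ in place of $\rho/2$, and the new $w_i$ is within $O(\rho)+o(1)<\tau$ of $\hat w_i$. By the uniqueness in Lemma~\ref{L:transit}, the segments are transits, so a tail of the orbit follows these symbols. We extend them to negative indices by going back and forth along one connection.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:flower}]
Part (1) follows from Propositions~\ref{P:realize} and~\ref{P:unique}, with the size bound coming from Lemma~\ref{L:transit} and \eqref{eq:height}.

Every orbit has one of the three types by Lemma~\ref{L:trap} and Proposition~\ref{P:exhaust}. The direction of an orbit of type (c) is close to a saddle line at the times $k_i$, and close to that of $e_i(1/2)$ halfway between them. So it has no limit, and the types are exclusive. This proves (2).

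An orbit of type (a) enters $\cT$, since $w$ increases by $1+o(1)$ at each step. So its points are interior to $K_r$ by Lemma~\ref{L:trap}. For the other types, fix $w_*\in\Sigma^-$ with $R_1<|w_*|<N/R_1$, and take $r$ so small that the points of the charts with $w=w_*$ lie outside $B_r$. A point $(w,\varphi^+(w))$ with $|w|>R_1$ is the limit, as $n\to\infty$, of the initial points of transits from $w$ to $w_*$. These points are not in $K_r$.

For a point of $D_\omega$, keep $w_0$, set $w_I=w_*$, and solve \eqref{eq:fixed} for $0<i<I$. The resulting orbit leaves $B_r$. By \eqref{eq:decay}, its initial point converges to the given one as $I\to\infty$. Since $f$ is a local homeomorphism, no point of type (b) or (c) is interior to $K_r$. Neither is the origin, which is a limit of points of type (b).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:periodic}]
A small periodic orbit has type (c), and its itinerary is periodic by Proposition~\ref{P:unique}. Conversely, the two-sided orbit following a periodic itinerary is periodic, by uniqueness. By \eqref{eq:decay}, the return map sends $D_\omega$ into itself and contracts $w$ by a factor of at least $2$. Its inverse does the same on the disk defined by the indices $i\leq0$. So the orbit is a saddle. The last claim follows from \eqref{eq:height} and the size bound of Lemma~\ref{L:transit}.
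\end{proof}

\section{The conjugacy}\label{sec:conjugacy}

In this section, we prove Theorem~\ref{T:camacho}. Let $F$ be the time-one map of $P$.

\paragraph{The linearized equation.}

Suppose each saddle line is tangent to a smooth invariant curve. There are at most two of these, so a change of coordinates tangent to the identity turns them into the saddle lines, without changing $P$. The germs $f_s=(1-s)F+sf$, for $s\in[0,1]$, have quadratic part $P$ and preserve the saddle lines. Our estimates are uniform in $s$, and $\varphi^\pm=0$ for each $f_s$. Put
\[
\cL X=X-(f_s)_*X,\qquad Y=(\partial_sf_s)\circ f_s^{-1}.
\]
Let $y_L$ be a linear form defining $L$. We measure a vector $X$ at a point $z$ off the saddle lines by
\[
\|X\|=\frac{|X|}{|z|}+\sum_{L\text{ saddle}}\left|\frac{y_L(X)}{y_L(z)}\right|.
\]
As $Y$ is $O(|z|^3)$ and tangent to these lines, $\|Y\|=O(|z|^2)$.

\begin{prop}\label{P:linear}
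Near $0$, the equation $\cL X=Y$ has a solution with $\|X\|$ bounded which is continuous in $(s,z)$, smooth off the saddle lines, and smooth along each punctured saddle line.
\end{prop}

\begin{proof}
Let $\theta$ be a cutoff function equal to $1$ on $B_{2r}$ and supported in $B_{3r}$. Define
\[
J^+Z=\sum_{k\geq0}\bigl(\theta\,(f_s)_*\bigr)^k(\theta Z),\qquad
J^-Z=-\sum_{k\geq1}\bigl(\theta\,f_s^*\bigr)^k(\theta Z).
\]
Where these sums are locally finite, $\cL J^\pm Z=Z$ on $B_r$. A term vanishes once the orbit along which it is carried leaves $B_{3r}$. We will split $Y$ into pieces for which one of the two sums is bounded.

\emph{Step 1. Near a saddle line.} In the chart, $\|\cdot\|$ is equivalent to $|\alpha|+|\alpha'|$, where $\alpha=dw/w$ and $\alpha'=du/u-\lambda\,dw/w$. Since the line is invariant, $u_1=u(1+\lambda/w+O(w^{-2}))$. So pushing a vector $X$ forward gives
\begin{equation}\label{eq:push}
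\alpha_1=(w/w_1)\,\alpha+O(w^{-2})\|X\|,\qquad \alpha_1'=\alpha'+O(w^{-2})\|X\|.
\end{equation}
Forward iterates thus have bounded norm on $\Re w\geq-2$, and backward iterates on $\Re w\leq2$.

Let $\psi$ be a smooth function of $\Re w$, equal to $0$ below $-1$ and to $1$ above $1$. Using a radius $r_0$ in place of $r$, put $J_LZ=J^+(\psi Z)+J^-((1-\psi)Z)$, where the sums are stopped when the orbit leaves the chart. Only the orbit segment between a point and the strip $|\Re w|\leq1$ contributes. Along it, $|w|$ and so $|u|$ grow by at most a bounded factor. Hence there is $\delta>0$, independent of $r_0$, such that on the cone $|u|\leq\delta$ the field $J_LZ$ is smooth away from $0$ and solves $\cL J_LZ=Z$ in $B_{r_0}$. If $\|Z\|=O(|z|^2)$, then $\|J_LZ\|=O(r_0)$.

We apply this twice. First, $\|\cL(u\partial_u)\|=O(|z|^2)$ by \eqref{eq:push}. So
\[
V_L=u\partial_u-J_L\cL(u\partial_u)
\]
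is smooth, vanishes on $L$, is invariant in $B_{r_0}$, and satisfies $\|V_L-u\partial_u\|=O(r_0)$. Second, let $\chi(u)$ be a cutoff equal to $1$ on $|u|\leq\delta/2$ and supported in $|u|<\delta$, and put
\[
Z=Y-\cL\Bigl(\sum_L\chi\,J_LY\Bigr).
\]
Near $0$, the field $Z$ vanishes on the cones $|u|\leq\delta/4$, satisfies $\|Z\|=O(|z|)$, and equals $Y$ on $\pm\cT$. It remains to solve $\cL X=Z$.

By Proposition~\ref{P:flow}(1) and its time reversal, the trajectory of a unit vector $z_0$ off the saddle lines enters $\cT$ in forward time, enters $-\cT$ in backward time, or is a rescaled connection. (On an attracting line, one of the first two holds.) Using a finite partition of unity on the sphere, we may assume that $Z$ is supported in a thin cone about the real ray through such a $z_0$. The cones are chosen first, then $r_0$, and then $r\ll r_0$.

\emph{Step 2. Trajectories entering a trap.} Suppose the trajectory of $z_0$ enters $\cT$. An orbit starting at a point $z$ in the support of $Z$ enters $\cT$ within $O(1/|z|)$ steps. Until then it has size comparable to $|z|$ and avoids a fixed cone about the saddle lines. By Lemma~\ref{L:trap}, all forward iterates along it have bounded norm. The sum of $\|Z\|$ over the orbit is bounded as well: there are $O(1/|z|)$ terms of size $O(|z|)$, followed by terms $O(w^{-2})$ in $\cT$. So $\|J^+Z\|$ is bounded. At a point $z'$ only $O(1/|z'|)$ terms contribute, so $J^+Z$ is smooth. It vanishes near the saddle lines. If the trajectory enters $-\cT$ in backward time, we use $J^-Z$ instead.

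\emph{Step 3. Connections.} Suppose $z_0$ lies on a rescaled connection from $L^-$ to $L^+$. Transport $V_{L^+}$ backward and $V_{L^-}$ forward along orbits to the support of $Z$. By invariance, this defines smooth fields $V^+$ and $V^-$ there. For the flow, the transported fields $u\partial_u$ are independent by \eqref{eq:variation}. So for small $r_0$, the $V^\pm$ are uniformly independent, and we can write $Z=Z^++Z^-$, with $Z^\pm$ a multiple of $V^\pm$ and $\|Z^\pm\|\leq C\|Z\|$. We take $X=J^+Z^++J^-Z^-$. By symmetry, it suffices to treat the first term.

Write the rescaled connection as a translate of $\gamma_b^-$, and fix a small $t>0$. An orbit starting at $z$ in the support of $Z$ comes close to $|z|\gamma_b^-(-t)$ in $O(1/|z|)$ steps. It then crosses the chart inside the cone $|u|<\delta/4$, with $uw^{-\lambda}$ nearly constant for a continuous branch. Unless it leaves $B_{3r}$, the coordinate $w$ passes above or below $0$, and the orbit arrives close to $|z|\gamma^+_{\kappa_\eps b}(t)$ after $O(1/|z|)$ more steps. Throughout this crossing, each transported term is a fixed multiple of $V_{L^+}$, apart from the factors $\theta$. By Proposition~\ref{P:flow}, $\gamma^+_{\kappa_\eps b}$ enters $\cT$, so the rest of the orbit behaves as in Step 2. Thus $\|J^+Z^+\|$ is bounded.

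During the crossing, $|uw^{-\lambda}|\asymp|z|^{\Re\lambda}$. So near a point off the saddle lines, only sources with $|z|$ bounded below contribute, and the sum is locally finite. In a thin cone about $L^+$, the sum is a bounded multiple of $V_{L^+}$, so it extends continuously by $0$. It vanishes near any other saddle line.

Adding these pieces to $\sum\chi J_LY$ and setting $X(0)=0$ gives the solution.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:camacho}]
Suppose the invariant curves exist, and consider the equation $dz/ds=X_s(z)$, with $X$ from Proposition~\ref{P:linear}. Along a solution, $\log|z|$ and $\log|y_L|$ have bounded derivatives. So solutions starting near $0$ exist for $s\in[0,1]$, and they cannot enter or leave the origin or a saddle line. As $X$ is smooth off the saddle lines and along each punctured saddle line, solutions are unique. They therefore depend continuously on initial values and define local homeomorphisms $h_s$. Since $\cL X=Y$, both $f_s\circ h_s(z)$ and $h_s\circ F(z)$ are solutions with initial value $F(z)$. Hence $f\circ h_1=h_1\circ F$.

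For the converse, say that a point is \emph{uniformly attracted} by a germ if the iterates tend to $0$ uniformly on a neighborhood of it. This notion is preserved by local conjugacies. By Theorem~\ref{T:flower}, it characterizes the orbits of type (a). The map $F$ has no gates. So a small two-sided orbit of $F$ which is not uniformly attracted lies in a saddle line, and is not uniformly attracted by $F^{-1}$ either.

Now suppose $m(L,\eps)\geq1$ for $f$. Choose $c\neq0$ such that $\gamma_c^-$ is not a rescaled connection, so that it enters $-\cT$ in backward time. For large $T$, as in \eqref{eq:center}, there is $w\in\Omega^\eps$ with $S(w)=-\kappa_\eps cT^{-\lambda}$ and $|w|\asymp\log T$. The point $(w,\varphi^+(w))$ has type (b), and $c^-=cT^{-\lambda}$ there by \eqref{eq:jump}. By Lemma~\ref{L:limit}(2), its backward orbit enters $-\cT$. This gives two-sided orbits of size $O(1/\log T)$ which are uniformly attracted by $f^{-1}$ but not by $f$. So $f$ is not conjugate to $F$.
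\end{proof}

\begin{thebibliography}{LRRS21}

\bibitem[Aba11]{Ab} M. Abate. Open problems in local discrete holomorphic dynamics. arXiv:1107.4876, 2011.

\bibitem[AT11]{AT} M. Abate and F. Tovena. Poincar\'e--Bendixson theorems for meromorphic connections and holomorphic homogeneous vector fields. \emph{J. Differential Equations} 251 (2011), 2612--2684.

\bibitem[ABW25]{ABW} P. Apisa, M. Bainbridge and J. Wang. Holonomy of affine surfaces. arXiv preprint, 2025.

\bibitem[AR11]{AR} M. Arizzi and J. Raissy. On \'Ecalle--Hakim's theorems in holomorphic dynamics. arXiv:1106.1710, 2011.

\bibitem[BT26]{BT} L. Boc Thaler. Spiral domains and Lavaurs-type renormalization for parabolic germs of $\C^2$. arXiv:2606.23247, 2026.

\bibitem[BCT25]{BCT} X. Buff, A. Ch\'eritat and G. Tahar. The affine geometry of meromorphic connections with irregular singularities. arXiv:2510.05677, 2025.

\bibitem[Cam78]{Cam} C. Camacho. On the local structure of conformal mappings and holomorphic vector fields in $\C^2$. \emph{Ast\'erisque} 59--60 (1978).

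\bibitem[\'Eca85]{Ec} J. \'Ecalle. \emph{Les fonctions r\'esurgentes, Tome III}. Publ. Math. d'Orsay, 1985.

\bibitem[GS01]{GS} V. Gelfreich and D. Sauzin. Borel summation and splitting of separatrices for the H\'enon map. \emph{Ann. Inst. Fourier} 51 (2001).

\bibitem[Hak98]{Hak} M. Hakim. Analytic transformations of $(\C^p,0)$ tangent to the identity. \emph{Duke Math. J.} 92 (1998).

\bibitem[LH26]{LH} L. L\'opez-Hernanz. Local dynamics of tangent to the identity biholomorphisms in dimension two. arXiv:2610.01520, 2026.

\bibitem[LRRS21]{LRRS} L. L\'opez-Hernanz, J. Raissy, J. Rib\'on and F. Sanz-S\'anchez. Stable manifolds of two-dimensional biholomorphisms asymptotic to formal curves. \emph{Int. Math. Res. Not.} (2021).

\bibitem[LR22]{LR} L. L\'opez-Hernanz and R. Rosas. A flower theorem in dimension two. arXiv:2210.06389, 2022.

\bibitem[Mor26]{Mor} K. Morvan. A flower theorem in $\C^n$. arXiv:2601.10235, 2026.

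\bibitem[Rob71]{Rob} J. W. Robbin. A structural stability theorem. \emph{Ann. of Math.} 94 (1971).

\bibitem[Shc82]{Shc} A. A. Shcherbakov. Topological classification of germs of conformal mappings with identity linear part. \emph{Moscow Univ. Math. Bull.} 37 (1982).

\bibitem[Shi67]{Shi} L. P. Shilnikov. On a Poincar\'e--Birkhoff problem. \emph{Math. USSR Sbornik} 3 (1967).

\end{thebibliography}

\end{document}
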